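\documentclass[a4paper,11pt,reqno]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}

\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\CAT}{CAT}
\newcommand{\uu}[1]{\underline{\underline{#1}}}
\newcommand{\uucd}{\mathop{\uu{\mathrm{cd}}}}
\newcommand{\uugd}{\mathop{\uu{\mathrm{gd}}}}
\newcommand{\frakF}{\mathfrak{F}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{An Eilenberg--Ganea Phenomenon for\\ Torsion-Free Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a torsion-free word hyperbolic group of cohomological
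dimension~$2$ and geometric dimension~$3$, both for free actions and for
actions with virtually cyclic stabilisers. In particular the Eilenberg--Ganea
Conjecture fails for finitely presented groups. The group is virtually special
and has a finite $3$-dimensional Eilenberg--Mac~Lane space.
\end{abstract}


\section{Introduction and Preliminaries}

Two dimensions are attached to a group $G$ and a family $\frakF$ of its
subgroups. The \emph{geometric dimension} $\gd_\frakF G$ is the least dimension
of a model for $E_\frakF G$, that is, of a $G$-CW-complex in which the members
of $\frakF$ have contractible fixed point sets and no other subgroup fixes a
point. The \emph{Bredon cohomological dimension} $\cd_\frakF G$ is the length of
a shortest projective resolution of the constant module over the orbit
category. We write $\gd G$ and $\cd G$ for the trivial family, and $\uugd G$,
$\uucd G$ and $\uu EG$ for the family of virtually cyclic subgroups. One always
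has $\cd_\frakF G\leq\gd_\frakF G\leq\max(3,\cd_\frakF G)$~\cite{EG,LM}. The
Eilenberg--Ganea problem asks whether $\cd_\frakF G=2$ and $\gd_\frakF G=3$ can
occur.

For the family of finite subgroups, Brady, Leary and Nucinkis~\cite{BLN} showed
that it can. Their examples are right-angled Coxeter groups whose nerve is an
acyclic $2$-complex that lies in no contractible $2$-complex. Fluch and
Leary~\cite{FL} proved that the word hyperbolic groups among these have
$\uucd=2$ and $\uugd=3$, and S\'anchez Salda\~na~\cite{SS} built further
examples out of them. Torsion is essential here, since the lower bound is read
off from the fixed point sets of involutions.

For the trivial family, the statement that no example exists is the
Eilenberg--Ganea Conjecture. Bestvina and Brady~\cite{BB} proposed candidates
for a counterexample, and a recent preprint of OpenAI~\cite{OEG} shows that one
of them has $\cd=2$ and $\gd=3$. That group is finitely generated and
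residually finite, but it is not finitely presented. The recent solutions of
Wall's $D(2)$ problem and of the relation gap problem~\cite{OD2,BBMN,Iv} concern
finitely presented groups, but these groups have torsion. As far as we know, no
finitely presented counterexample to the conjecture has been found before. We
show that the phenomenon of~\cite{FL} occurs among hyperbolic groups without
torsion, and that it then occurs for free actions as well.

\begin{maintheorem}
There is a torsion-free word hyperbolic group $G$ with
\begin{equation*}
  \cd G=\uucd G=2 \qquad\text{and}\qquad \gd G=\uugd G=3.
\end{equation*}
Moreover, $G$ is virtually compact special and has a finite $3$-dimensional
Eilenberg--Mac~Lane space.
\end{maintheorem}

By~\cite{HW} the group $G$ is linear over $\Z$, and so residually finite. Its
Eilenberg--Mac~Lane space is an aspherical counterexample to the $D(2)$ problem.
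There is also a relation gap.

\begin{corollary}\label{cor:gap}
The group $G$ has a finite presentation $F/R$ whose relation module $R/[R,R]$
is free of finite rank $r$, although $R$ is not the normal closure of $r$
elements.
\end{corollary}

Section~\ref{sec:vc} reduces the Main Theorem to the trivial family. In
Section~\ref{sec:plugs} we construct $3$-manifolds that can be attached to an
aspherical space along an arbitrary map of their boundary without destroying
asphericity. In Section~\ref{sec:group} we obtain $G$ by attaching them to a
graph of spaces with cyclic edge groups. The two dimensions are computed in
Theorems~\ref{thm:gd} and~\ref{thm:cd}.

The lower bound comes from Howie's tower argument~\cite{Ho}, combined with a
character as in~\cite{OD2}. We apply it to an infinitely generated subgroup
of~$G$, in which a branching process kills all twisted second homology. The
presentation in Lemma~\ref{lem:seed} is modelled on the examples
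of~\cite{OD2,BBMN}, which draw on~\cite{BT}. Proposition~\ref{prop:plug} is a
form of relative hyperbolisation~\cite{DJW,FM} with control of homology. We
quote no result from the 2026 preprints in the proofs.

It remains open whether the torsion-free subgroups of finite index in the
Coxeter groups of~\cite{FL} have geometric dimension~$3$; see~\cite{LP} for a
discussion. Nor do we know the geometric dimension of the special subgroups of
finite index in~$G$.

\medskip

We write $[a,b]=aba^{-1}b^{-1}$ and ${}^ba=bab^{-1}$. Homology has integer
coefficients unless others are shown. A \emph{character} is a homomorphism
$\rho$ to $\C^*$, and $H_*(-;\rho)$ is homology with coefficients in $\C$
twisted by $\rho$. The closed orientable surface of genus $g$ is $S_g$.


\section{The Virtually Cyclic Case}\label{sec:vc}

\begin{proposition}\label{prop:vc}
If $G$ is a torsion-free hyperbolic group with $\cd G=2$ and $\gd G=3$, then
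$\uucd G=2$ and $\uugd G=3$.
\end{proposition}

\begin{proof}
Any model for $EG$ can be enlarged to a model for $\uu EG$ by cells of dimension
at most $2$~\cite[Proposition~9]{JPL}. Hence $\uugd G\leq3$, and for each Bredon
module $A$ the third Bredon cohomology group embeds in $H^3(G;A(G/1))=0$. So
$\uucd G\leq2$, as in~\cite{FL}. Equality holds because a countable group with
$\uucd\leq1$ is locally virtually cyclic~\cite{De}.

Suppose that $E$ is a $2$-dimensional model for $\uu EG$. For a maximal cyclic
subgroup $C=\langle c\rangle$, let $E_C$ be the ascending union of the fixed
point sets of the elements $c^{n!}$. The subcomplexes $E_C$ are contractible and
pairwise disjoint, the stabiliser of $E_C$ is $C$, and $G$ acts freely away from
them. Collapse each of them to a point. This gives a contractible
$2$-dimensional $G$-CW-complex with cyclic vertex stabilisers in which all other
stabilisers are trivial. For any contractible $G$-CW-complex, $\gd G$ is at most
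the supremum of $\dim\sigma+\gd G_\sigma$ over its cells
$\sigma$~\cite[Section~7.3]{Ge}. Thus $\gd G\leq2$, a contradiction.
\end{proof}


\section{Cube Complexes and Plugs}\label{sec:plugs}

Call a group \emph{admissible} if it is torsion-free, word hyperbolic and
virtually compact special. Finitely generated free groups and hyperbolic surface
groups are admissible. We use the following known results.

\begin{itemize}
\item[(A)] A hyperbolic group that acts cocompactly on a $\CAT(0)$ cube complex,
with quasiconvex and virtually compact special cell stabilisers, is virtually
compact special~\cite[Theorem~D]{GM}.

\item[(B)] The fundamental group of a finite acylindrical graph of hyperbolic
groups with quasiconvex edge groups is hyperbolic, and the vertex groups are
quasiconvex in it~\cite{BF,Ka}.

\item[(C)] If a group acts on a connected fine hyperbolic graph with finitely
many orbits of edges, trivial edge stabilisers and hyperbolic vertex
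stabilisers, then it is hyperbolic and the vertex stabilisers are quasiconvex.
(It is hyperbolic relative to them~\cite{Bo}, and \cite[Corollary~2.41 and
Lemma~5.4]{Os} apply.) Here \emph{fine} means that each edge lies in only
finitely many circuits of each length.

\item[(D)] A complex of groups over a finite piecewise Euclidean (respectively
hyperbolic) complex, whose local developments are locally $\CAT(0)$
(respectively $\CAT(-1)$), is developable. Its simply connected development is
$\CAT(0)$ (respectively $\CAT(-1)$) \cite[III.$\mathcal C$.4.17]{BH}.

\item[(E)] A finite flag complex without empty squares is $\CAT(1)$ when its
simplices are regular and spherical, with a common edge length at most $\pi/2$
and sufficiently close to it \cite[Appendix~I.6]{Da}.

\item[(F)] If $u,y_1,\dots,y_m$ lie in a free group and no $y_i$ commutes
with~$u$, then $y_1u^{n_1}\cdots y_mu^{n_m}\neq1$ whenever all $|n_i|$ are
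large~\cite{Ba}.
\end{itemize}

\begin{lemma}\label{lem:cyclic}
Let $\Gamma$ be the fundamental group of a finite graph of admissible groups in
which each edge group is trivial or maximal cyclic in both adjacent vertex
groups. Let $D$ be the graph whose vertices are the conjugacy classes of maximal
cyclic subgroups in the vertex groups, with one edge for each non-trivial edge
group. If $D$ is a forest, then $\Gamma$ is admissible and the non-trivial edge
groups are maximal cyclic in $\Gamma$.
\end{lemma}

\begin{proof}
In a torsion-free hyperbolic group, maximal cyclic subgroups are malnormal and
distinct ones meet trivially. Suppose that a non-trivial element fixes a reduced
path in the Bass--Serre tree. Then consecutive edges have the same stabiliser,
and they lie in different orbits under the stabiliser of their common vertex. So
the path projects to a reduced path in $D$ and has bounded length. Now (B) and
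(A) show that $\Gamma$ is admissible.

If $h^n$ generates the stabiliser of an edge, then $h$ fixes a vertex. All edges
on the path from that edge to this vertex have stabiliser $\langle h^n\rangle$,
so $h\in\langle h^n\rangle$.
\end{proof}

By a \emph{Lagrangian} in $H_1(S_n)$ we mean an isotropic direct summand of
rank~$n$. The homeomorphisms of $S_n$ act transitively on Lagrangians.

\begin{lemma}\label{lem:handle}
Let $n\geq g+2$ be even, let $\Lambda\subset H_1(S_n)$ be a Lagrangian and let
$\Phi\subset\pi_1S_n\setminus\{1\}$ be finite. Then $S_n$ bounds a handlebody
$B$, containing a handlebody $B'$ of genus $g$ in its interior, such that
\begin{enumerate}
\item $\Lambda$ is the kernel of $H_1(S_n)\to H_1(B)$;
\item $B$ is obtained from a collar neighbourhood of $B'$ by attaching
$1$-handles;
\item no element of $\Phi$ dies in the free group $\pi_1(B/B')$.
\end{enumerate}
\end{lemma}

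\begin{proof}
Let $\Sigma$ have genus $n/2$ and one boundary circle. Identify $S_n$ with the
boundary of $B=\Sigma\times[0,1]$ in such a way that the first condition holds.
The Dehn twist along $\partial\Sigma\times\{1/2\}$ acts trivially on homology.
By (F), after changing the identification by a high power of this twist, no
element of $\Phi$ dies in $\pi_1B$.

Let $s_1,\dots,s_n$ be a basis of $\pi_1B$ given by a handle decomposition.
Substitute for $s_1,\dots,s_g$ in turn high powers of suitable words in the
later generators. By (F) this gives a retraction $r$ onto
$\langle s_{g+1},\dots,s_n\rangle$ that kills no element of $\Phi$. Its kernel
is normally generated by the elements $s_ir(s_i)^{-1}$ for $i\leq g$. After
handle slides these are represented by $g$ of the handles, and we let $B'$ be a
slightly shrunk copy of the handlebody that they span.
\end{proof}

\begin{proposition}\label{prop:plug}
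For each $g\geq1$ there are a compact connected $3$-manifold $P_g$ with boundary
$S_g$ and standard generators $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ of
$\pi_1S_g$ with the following properties.
\begin{enumerate}
\item $H_2(P_g)=0$, the $\alpha_i$ form a basis of $H_1(P_g)$, and the $\beta_i$
are null-homologous in $P_g$.
\item If $Z$ is a connected aspherical CW-complex and $f\colon S_g\to Z$ is any
cellular map, then $Z\cup_fP_g$ is aspherical and $\pi_1Z$ embeds in its
fundamental group as a malnormal subgroup.
\item If moreover $\pi_1Z$ is admissible, then so is $\pi_1(Z\cup_fP_g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A cube complex.} Fix an even $n\geq g+2$ and put $k=2n+1$. Identify
opposite sides of a regular $2k$-gon by translations, and cut it into $2k$
triangles from its centre. The resulting surface $S$ is orientable of genus~$n$.
It has three vertices $v_1,v_2,v_3$, and each is a corner of every triangle.

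Take a cube $[0,1]^3$ for each triangle. Whenever two triangles share their side
opposite $v_i$, glue their cubes by the identity along the two faces on which
the $i$th coordinate is $0$ or $1$. Call the result $Q$. All the triangles are
arranged in one cycle around each $v_i$. Hence the $1$-skeleton of $Q$ is that
of a single cube, and $Q$ is simply connected. The link of each vertex
$\eps\in\{0,1\}^3$ is a copy $S_\eps$ of $S$. Removing small neighbourhoods of
the vertices leaves a compact $3$-manifold $Q^\circ$ with boundary
$\bigsqcup S_\eps$.

The universal cover of $S$ is a tiling of the hyperbolic plane with $2k$
triangles at each vertex, which is a flag complex without empty squares. Let
$\Phi\subset\pi_1S$ be a finite set representing all essential closed edge paths
of length at most $4$. A regular cover of $S$ whose group misses $\Phi$ is again
a flag complex without empty squares, since its short cycles lift to the plane.

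Write $H_1(S)=\Lambda\oplus\Lambda'$ with both summands Lagrangian. Attach to
each $S_\eps$ a handlebody $B_\eps\supset B'_\eps$ from Lemma~\ref{lem:handle},
using $\Lambda$ if $\eps_1+\eps_2+\eps_3\leq1$ and $\Lambda'$ otherwise. This
gives a closed $3$-manifold $W$. Let $P_g$ be $W$ with the interior of $B'_0$
removed, where $0=(0,0,0)$.

\emph{Homology.} For $h\in H_1(S)$ let $h_\eps$ be its image under
$H_1(S_\eps)\to H_1(Q^\circ)$. These classes generate $H_1(Q^\circ)$, because
$H_1(Q)=0$. Represent $h$ by a cycle in the dual graph of $S$. In $Q^\circ$, a
dual edge crossing a side opposite $v_i$ can be pushed to the path that joins
the centres of the two cubes through the face with $i$th coordinate $\eps_i$.
This path depends on $\eps_i$ alone. Therefore $h_\eps$ is an affine function of
$\eps$.

An affine function on $\{0,1\}^3$ is zero if it vanishes at a vertex and its
three neighbours. So all $h_\eps$ die in $H_1(W)$, both for $h\in\Lambda$ and
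for $h\in\Lambda'$. Thus $W$ is a homology sphere. By Alexander duality
$H_2(P_g)=0$ and $H_1(P_g)\cong\Z^g$. The map $H_1(\partial P_g)\to H_1(P_g)$ is
onto and its kernel is a Lagrangian. Choosing the $\beta_i$ to span this kernel
proves the first part.

\emph{Asphericity.} Put $Z_\eps=B_\eps$ for $\eps\neq0$, and
$Z_0=Z\cup_f(B_0\setminus\operatorname{int}B'_0)$. The space $Z_0$ is homotopy
equivalent to the wedge of $Z$ and $n-g$ circles. So $Z'=Z\cup_fP_g$ is the
union of $Q^\circ$ and the disjoint aspherical spaces $Z_\eps$, and collapsing
these gives $Q$. This exhibits $\pi_1Z'$ as the fundamental group of a complex
of groups over $Q$, with the groups $\pi_1Z_\eps$ at the vertices and trivial
groups elsewhere.

The local development at $\eps$ is a cone on disjoint copies of the cover of $S$
belonging to the kernel of $\pi_1S\to\pi_1Z_\eps$. This kernel dies in the free
group $\pi_1(B_\eps/B'_\eps)$. By residual finiteness it lies in a normal
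subgroup of finite index that misses $\Phi$. So each component of the link
covers a finite flag complex without empty squares. By (E) the links are
$\CAT(1)$, both when the cubes are Euclidean and when they are small regular
hyperbolic cubes.

By (D) the groups $\pi_1Z_\eps$ embed in $\pi_1Z'$, and the development $\Delta$
is a $\CAT(0)$ cube complex that also carries a $\CAT(-1)$ metric. It is
obtained from the universal cover of $Z'$ by collapsing each component of the
preimage of each $Z_\eps$. These components are contractible, so $Z'$ is
aspherical. Cubes of positive dimension in $\Delta$ have trivial stabilisers,
and an element fixing two vertices fixes the geodesic between them. Hence vertex
stabilisers are malnormal. As $\pi_1Z$ is a free factor of $\pi_1Z_0$, the
second part follows.

\emph{Admissibility.} The $1$-skeleton of $\Delta$ is hyperbolic. To see that it
is fine, note that a circuit of length $\ell$ in a $\CAT(0)$ cube complex bounds
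a mod~$2$ chain of at most $\ell^2$ squares. We may take these squares to be
connected through shared edges, because no proper non-empty subset of a circuit
is a cycle. Each edge of $\Delta$ lies in only $2k$ squares, so only finitely
many such chains contain a given edge.

The vertex stabilisers are admissible by Lemma~\ref{lem:cyclic}, and a finite
subgroup of $\pi_1Z'$ fixes a point of $\Delta$. So (C) and (A) prove the third
part.
\end{proof}

We call $P_g$ a \emph{plug}. By passing to direct limits, one may attach
countably many plugs to $Z$. The result is aspherical and $\pi_1Z$ embeds in its
fundamental group.

\begin{lemma}\label{lem:MV}
Let $Z$ be aspherical with $\cd\pi_1Z\leq2$, and let $Z'$ be obtained by
attaching plugs along maps $f_i\colon S_{g_i}\to Z$.
\begin{enumerate}
\item If $H^2(Z;A)\to\prod_iH^2(S_{g_i};A)$ is onto for each $\pi_1Z$-module
$A$, then $\cd\pi_1Z'\leq2$.
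\item Let $\rho$ be a character of $\pi_1Z'$ that is trivial on each plug. If
the surfaces span $H_2(Z;\rho)$, and their curves $\beta_j$, taken all together,
are linearly independent in $H_1(Z;\rho)$, then $H_2(Z';\rho)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts follow from Mayer--Vietoris sequences. For the first, a plug has
non-empty boundary and hence no third cohomology with any coefficients. For the
second, plugs have no second homology, so it suffices that
\begin{equation*}
  \bigoplus_iH_1(S_{g_i};\C)\longrightarrow
  H_1(Z;\rho)\oplus\bigoplus_iH_1(P_{g_i};\C)
\end{equation*}
be injective. A class that dies in the plugs is a combination of the curves
$\beta_j$, and these are independent in $Z$.
\end{proof}


\section{The Construction of the Group}\label{sec:group}

We need two kinds of vertex space. The first is a hyperbolic substitute for the
exterior of a knot with trivial Alexander polynomial.

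\begin{lemma}\label{lem:cap}
There is a finite aspherical $3$-complex $K_0$ whose fundamental group is
admissible, has $\cd\leq2$, and contains elements $\lambda,\mu,\lambda',\mu'$
such that
\begin{enumerate}
\item $[\lambda,\mu][\lambda',\mu']=1$, and $\langle\lambda\rangle$ is maximal
cyclic;
\item $\lambda$ and $\lambda'$ lie in a perfect, finitely normally generated
normal subgroup $\Pi_K$, and the quotient by $\Pi_K$ is free on $\mu,\mu'$;
\item $H_2(K_0;\C)=0$.
\end{enumerate}
In particular $\mu,\mu'$ form a basis of $H_1(K_0)$.
\end{lemma}

\begin{proof}
Let $L$ be the complex of the presentation
\begin{equation*}
  \langle p,q,\mu,p',q',\mu'\mid [[p,q],\mu]\,[[p',q'],\mu']\rangle,
\end{equation*}
and put $\lambda=[p,q]$ and $\lambda'=[p',q']$. Up to homotopy, $L$ is a surface
of genus~$2$ with punctured tori attached along $\lambda$ and $\lambda'$. So it
is aspherical. By Lemma~\ref{lem:cyclic}, $\pi_1L$ is admissible and
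$\langle\lambda\rangle$ is maximal cyclic in it. In the free group the relator
equals
\begin{equation*}
  [p,q]\,[{}^\mu q,{}^\mu p]\,[p',q']\,[{}^{\mu'}q',{}^{\mu'}p'].
\end{equation*}
Hence there is a map $f\colon S_4\to L$ that sends
$\alpha_1,\beta_1,\dots,\alpha_4,\beta_4$ to these eight entries and passes
exactly once over the $2$-cell of $L$. Put $K_0=L\cup_fP_4$.

By Proposition~\ref{prop:plug}, $K_0$ is aspherical with admissible fundamental
group. By malnormality $\langle\lambda\rangle$ stays maximal cyclic. The curves
$\beta_i$ are homologous in $L$ to $q,p,q',p'$, so both parts of
Lemma~\ref{lem:MV} apply, the second with the trivial character.

Let $\Pi_K$ be the normal closure of $\pi_1P_4$. It contains $p,q,p',q'$, and
the quotient is free on $\mu,\mu'$. The normal subgroup $[\Pi_K,\Pi_K]$ contains
each $\beta_i$. It therefore contains each $\alpha_i$, which is conjugate in
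$\pi_1L$ to some $\beta_j$. As the $\alpha_i$ generate $H_1(P_4)$, the group
$\Pi_K$ is perfect.
\end{proof}

\begin{lemma}\label{lem:seed}
There is a finite aspherical $3$-complex $M_0$ whose fundamental group is
admissible, has $\cd\leq2$, and has a character $\rho$, an element $x$ and a
perfect, finitely normally generated normal subgroup $\Pi_M$ such that
\begin{equation*}
  H_2(M_0;\rho)=0,\qquad \rho(x)=-1,\qquad x^2\in\Pi_M.
\end{equation*}
\end{lemma}

\begin{proof}
In the free group on $x,y,t$ put $y'=tyt^{-1}$ and
\begin{equation*}
  r_1=xyx^{-1}y^2,\qquad r_2=y'x{y'}^{-1}x.
\end{equation*}
Neither word is a proper power. Let $M_0$ consist of the rose on $x,y,t$ and two
copies of $K_0$, with an annulus joining $r_i$ to $\lambda$ in the $i$th copy.
It is aspherical, and its fundamental group has $\cd\leq2$ and is admissible by
Lemma~\ref{lem:cyclic}.

Let $\omega$ be a primitive cube root of unity. Define $\rho$ by $x\mapsto-1$,
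$y\mapsto\omega$ and $t\mapsto1$, and let it be trivial on both copies of $K_0$.
The Fox derivatives satisfy
\begin{equation*}
  \rho(\partial r_1/\partial x)=1-\omega,\qquad
  \rho(\partial r_1/\partial t)=0,\qquad
  \rho(\partial r_2/\partial t)=2(1-\omega).
\end{equation*}
So $r_1,r_2$ are independent in the twisted homology of the rose. Since
$H_2(K_0;\C)=0$, it follows that $H_2(M_0;\rho)=0$.

In $\Gamma_0=\langle x,y,t\mid r_1,r_2\rangle$ put $u=x^2$, $v=y^3$ and
$v'=tvt^{-1}$. Then $uyu^{-1}=y^4$ and $v'x{v'}^{-1}=x^{-1}$, whence
\begin{equation*}
  [u,y]=v,\qquad [u,v]=v^3,\qquad [v',x]=u^{-1},\qquad [v',u]=u^{-2}.
\end{equation*}
Let $U$ be the normal closure of $u$ and $v$. In the $\Gamma_0$-module $H_1(U)$
these equations read
\begin{equation*}
  v=(1-y)u,\qquad 3v=0,\qquad u=(x-1)tv,\qquad 2u=0.
\end{equation*}
Thus $2v=0$, so $v=0$ and $u=0$. Hence $U$ is perfect.

Let $\Pi_M$ be the normal closure in $\pi_1M_0$ of $x^2$, $y^3$ and both copies
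of $\Pi_K$. Killing the copies of $\Pi_K$ leaves the free product of $\Gamma_0$
and a free group, in which $\Pi_M$ becomes the normal closure of $U$. So $\Pi_M$
is an extension of perfect groups, and is perfect.
\end{proof}

\subsection*{The graph of spaces}

Put $K=K_0\vee S^1$ and $M=M_0\vee S^1$, call the new generator $z$ in both
cases, and set $\rho(z)=1$. Replace $\Pi_K$ and $\Pi_M$ by their normal closures
in the larger groups, which are still perfect. If non-trivial elements $c_i$
normally generate the old subgroup, then the elements $c_izc_iz^{-1}$ and
$c_i^2zc_iz^{-1}$ normally generate the new one. They are not proper powers and
are not conjugate into the old group. After discarding repetitions we obtain
finite normal generating sets $\calC_K$ of $\Pi_K$ and $\calC_M$ of $\Pi_M$,
with $\lambda\notin\calC_K$, such that the elements of $\calC_K\cup\{\lambda\}$
generate pairwise non-conjugate maximal cyclic subgroups, and so do those
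of~$\calC_M$.

Since $\Pi_M$ is perfect, each $c\in\calC_M$ is a product of commutators $[a,b]$
in which $a$ and $b$ are conjugates of elements of $\calC_M$. Fix one such
expression for each $c$. In the same way, fix an expression in conjugates of
elements of $\calC_K$ for each element of $\calC_K\cup\{\lambda,\lambda^{-1}\}$.
We call the entries of these commutators \emph{letters}, and we regard different
occurrences as different letters. For a large enough $d$, number the letters of
$M$, and separately those of $K$, by distinct integers from $\{1,\dots,d\}$.

Let $\Theta$ be the directed graph with vertices $0,1,\dots,d$ and the following
labelled edges:
\begin{itemize}
\item an edge $0\to1$ with label $c$, for each $c\in\calC_M$;
\item an edge $i\to1$ with label $c$, for each $c\in\calC_K$ and
$1\leq i\leq d$;
\item an edge $i\to i+1$ with label $\lambda$, for $1\leq i<d$.
\end{itemize}
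Let $Z$ be the graph of spaces over $\Theta$ with $M$ at the vertex $0$ and a
copy of $K$ at every other vertex. For each edge, an annulus joins its label in
the initial space to $\lambda$ in the terminal space. Each annulus has a single
$2$-cell, and the arcs joining the base points form a copy of $\Theta$ in $Z$.

The complex $Z$ is aspherical and $\cd\pi_1Z\leq2$. The edges of the graph $D$
of Lemma~\ref{lem:cyclic} form a path through the $d$ copies of
$\langle\lambda\rangle$, with leaves attached at its first vertex. So $\pi_1Z$
is admissible.

\subsection*{The surfaces}

Let $T$ be the universal covering tree of $\Theta$ and let $\widehat Z$ be the
corresponding cover of $Z$. Using $T\subset\widehat Z$ as a base, we regard the
vertex groups as subgroups of $\pi_1\widehat Z$. A \emph{descendant} of a vertex
of $T$ is the end of a directed path, possibly trivial, starting there.

Let $a$ be the letter with number $i$ at a vertex $v$ of $T$. Write
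$a=\gamma c\gamma^{-1}$, where $c$ belongs to $\calC_M$ or $\calC_K$ and
$\gamma$ lies in the group at $v$. We make this choice once for each letter of
$M$ and of $K$. Starting at $v$, follow the edge labelled $c$ and then $i-1$
edges labelled $\lambda$, arriving at a vertex $w(a)$. The element $\lambda$ at
$w(a)$ equals $c$ in $\pi_1\widehat Z$. Let $K(a)$ be the conjugate by $\gamma$
of the copy of $\pi_1K_0$ at $w(a)$. Its element $\lambda$ is $a$, and we denote
its other three distinguished elements by $\mu_a,\lambda'_a,\mu'_a$. Thus
\begin{equation}\label{eq:cap}
  [a,\mu_a]\,[\lambda'_a,\mu'_a]=1 .
\end{equation}

Now let $e$ be an edge of $T$. Multiplying the expression for its label at the
initial vertex by the expression for $\lambda^{-1}$ at the terminal vertex gives
a relation
\begin{equation}\label{eq:basic}
  \prod_{j=1}^m[a_j,b_j]=1 .
\end{equation}
We call the $a_j$ and $b_j$ the \emph{letters of $e$}. The
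relation~\eqref{eq:basic} is represented by a map $J_e$ from a surface, which
passes once over the annulus of $e$ and otherwise stays in the two vertex
spaces. Let $H_e$ be the subgroup generated by the elements
$a,\mu_a,\lambda'_a,\mu'_a$ for all letters $a$ of $e$.

A relation $\prod[g_j,h_j]=1$ with entries in a group $H$ defines a homomorphism
from a surface group to $H$, and hence a class in $H_2(H)$. The next lemma
replaces~\eqref{eq:basic} by the relation along which we attach a plug.

\begin{lemma}\label{lem:surface}
The relation
\begin{equation}\label{eq:main}
  \prod_{j=1}^m
  [a_j,\,b_j\mu_{a_j}]\;[{}^{b_j}\lambda'_{a_j},\,{}^{b_j}\mu'_{a_j}]\;
  [b_j,\,\mu_{b_j}]\;[\lambda'_{b_j},\,\mu'_{b_j}]=1
\end{equation}
holds, and its entries generate $H_e$. Its class in $H_2(H_e)$ is the sum of the
class of~\eqref{eq:basic} and the classes of~\eqref{eq:cap} for all letters $a$
of $e$.
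\end{lemma}

\begin{proof}
In any group $[a,b\mu]=[a,b]\cdot{}^b[a,\mu]$. So the $j$th factor
of~\eqref{eq:main} is identically equal to
\begin{equation*}
  [a_j,b_j]\cdot{}^{b_j}\bigl([a_j,\mu_{a_j}][\lambda'_{a_j},\mu'_{a_j}]\bigr)
  \cdot\bigl([b_j,\mu_{b_j}][\lambda'_{b_j},\mu'_{b_j}]\bigr),
\end{equation*}
and the relation holds. The entries generate $H_e$ because each $b_j$ is itself
an entry. Write $H_e=F/R$ with $F$ free. In Hopf's formula
$H_2(H_e)=(R\cap[F,F])/[F,R]$, the class of a relation is the product of the
commutators of any lifts of its entries. The two bracketed terms above lift to
$R$, which is central modulo $[F,R]$. This proves the last claim.
\end{proof}

Let $f_e\colon S_{4m}\to\widehat Z$ be a cellular map that sends the curves
$\alpha_i$ to the first entries and the curves $\beta_i$ to the second entries
of the commutators in~\eqref{eq:main}. We choose these maps equivariantly under
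the deck group $\pi_1\Theta$, and so that the image of $f_e$ lies over the
descendants of the initial vertex of $e$. Attach a plug $P_e$ along each $f_e$
to obtain a complex $\widehat Y$, and put
\begin{equation*}
  Y=\widehat Y/\pi_1\Theta,\qquad G=\pi_1Y .
\end{equation*}
Then $Y$ is obtained from $Z$ by attaching one plug for each edge of $\Theta$.
By Proposition~\ref{prop:plug} it is a finite aspherical $3$-complex, and $G$ is
torsion-free, hyperbolic and virtually compact special.


\section{The Geometric Dimension}

We begin with the obstruction. For elements of finite order an obstruction of
this kind is used in~\cite{OD2}, and the proof is a tower argument as
in~\cite{Ho}.

\begin{lemma}\label{lem:tower}
Let $E$ be a connected CW-complex of dimension at most $2$, not necessarily
finite, and let $\rho$ be a character of $\pi_1E$ with $H_2(E;\rho)=0$. Then
$\rho$ is trivial on each finitely generated subgroup with finite
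abelianisation.
\end{lemma}

\begin{proof}
Such a subgroup is a quotient of a finitely presented group with finite
abelianisation. We may assume that $E$ is simplicial. It therefore suffices to
show that $\rho$ pulls back to the trivial character under any simplicial map
$C\to E$, where $C$ is a finite connected complex with $H^1(C)=0$.

Consider factorisations $C\to E'\to E$ in which $E'$ is a simplicial complex of
dimension at most $2$, the first map is simplicial and onto, and
$H_2(E';\rho)=0$. The image of $C$ gives one, because second homology injects
under inclusions of $2$-complexes. Choose one in which $E'$ has as many vertices
as possible.

Suppose that $E'$ has a connected infinite cyclic cover. The twisted boundary
map in degree $2$ of this cover is a matrix over $\C[s^{\pm1}]$. It is injective
at $s=1$, and hence injective. The map from $C$ lifts to the cover, and its
image $E''$ therefore satisfies $H_2(E'';\rho)=0$. By maximality the surjection
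$E''\to E'$ is bijective on vertices, so it is an isomorphism. Its inverse is a
section of the cover, which is impossible.

Thus $H^1(E')=0$, and so $\chi(E')\geq1$. If $\rho$ were non-trivial on
$\pi_1E'$, then $H_0(E';\rho)=0$ and $\chi(E')=-\dim H_1(E';\rho)\leq0$.
\end{proof}

Fix a vertex $o$ of $T$ over the vertex $0$, and let $T^+$ be the subtree
spanned by its descendants. Every vertex of $T^+$ other than $o$ carries a copy
of $K$ and has exactly one incoming edge in $T^+$. Let $Z^+$ be the part of
$\widehat Z$ over $T^+$, and put
\begin{equation*}
  X=Z^+\cup\bigcup_{e\subset T^+}P_e,\qquad N=\pi_1X .
\end{equation*}
The complex $X$ is aspherical, and $\pi_1Z^+$ embeds in both $N$ and
$\pi_1\widehat Z$. Hence $X\cup\widehat Z$ is aspherical and its fundamental
group is an amalgam containing $N$. Since $\widehat Y$ is obtained from
$X\cup\widehat Z$ by attaching further plugs, $N$ is a subgroup of $G$.

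The character $\rho$ of the group at $o$ is trivial on the perfect group
$\Pi_M$. It therefore extends to $\pi_1Z^+$, trivially on all other vertex
groups. This extension is trivial on each $H_e$, so it extends to $N$, trivially
on each plug.

\begin{lemma}\label{lem:vanish}
$H_2(N;\rho)=0$.
\end{lemma}

\begin{proof}
We check the hypotheses of the second part of Lemma~\ref{lem:MV}. Each vertex
space $Z_v$ of $Z^+$ has $H_2(Z_v;\rho)=0$. Each annulus is attached along
curves that lie in perfect subgroups of the vertex groups, and these curves
vanish in twisted homology. So the Mayer--Vietoris sequence of the tree of
spaces gives
\begin{equation*}
  H_2(Z^+;\rho)\cong\bigoplus_{e\subset T^+}\C
  \qquad\text{and}\qquad
  \bigoplus_{v\in T^+}H_1(Z_v;\rho)\hookrightarrow H_1(Z^+;\rho).
\end{equation*}
The surfaces $J_e$ form a basis of the first group. The classes
of~\eqref{eq:cap} vanish in it, since $H_2(K_0;\C)=0$. By
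Lemma~\ref{lem:surface} the surfaces $f_e$ also form a basis.

Every letter vanishes in $H_1(Z^+;\rho)$. Hence, up to non-zero scalars, the
second entries of~\eqref{eq:main} represent the classes of $\mu$ and $\mu'$ at
the vertices $w(a)$, where $a$ runs through the letters of $e$. To see that all
these classes are independent, it remains to check that no vertex $w(a)$ is used
twice.

A letter at a vertex $v$ belongs to at most one edge of $T^+$. Indeed, $v$ has
at most one outgoing edge with any given label, and the expression for
$\lambda^{-1}$ is used only by the incoming edge. Moreover $w(a)$ determines the
letter $a$. The number $i$ of $a$ is the image of $w(a)$ in $\Theta$, and $v$ is
the $i$th ancestor of $w(a)$ in $T^+$.
\end{proof}

\begin{lemma}\label{lem:perfect}
The element $x$ of the group at $o$ lies in a finitely generated subgroup of $N$
with finite abelianisation.
\end{lemma}

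\begin{proof}
Let $c\in\calC_M$ and let $e$ be the edge leaving $o$ with label $c$. Let
$A_c\leq N$ be generated by the image of $\pi_1P_e$ and the groups $K(a)$ for
the letters $a$ of $e$. This group is finitely generated and contains $c$. We
claim that it is perfect.

The elements $a$ and $\lambda'_a$ vanish in $H_1(K(a))$, so all first entries
of~\eqref{eq:main} vanish in $H_1(A_c)$. They generate $H_1(P_e)$. Hence the
image of $\pi_1P_e$ vanishes in $H_1(A_c)$, and with it all second entries. Thus
$\mu_a$ and $\mu'_a$ vanish for each letter $a$ of $e$. These two elements
generate $H_1(K(a))$, which proves the claim.

Now $x^2\in\Pi_M$ lies in a subgroup $A$ generated by finitely many conjugates
of the groups $A_c$. As $A$ is perfect, the abelianisation of
$\langle A,x\rangle$ has order at most $2$.
\end{proof}

\begin{theorem}\label{thm:gd}
$\gd G=3$.
\end{theorem}

\begin{proof}
The complex $Y$ shows that $\gd G\leq3$. If $\gd G\leq2$, then the subgroup $N$
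has an Eilenberg--Mac~Lane space $E$ of dimension at most $2$. By
Lemma~\ref{lem:vanish} we have $H_2(E;\rho)=0$. Lemmas~\ref{lem:tower}
and~\ref{lem:perfect} then give $\rho(x)=1$, whereas $\rho(x)=-1$.
\end{proof}


\section{The Cohomological Dimension}

\begin{theorem}\label{thm:cd}
$\cd G=2$.
\end{theorem}

\begin{proof}
Choose a lift to $T$ of each edge $e$ of $\Theta$, and use it to define
$H_e\leq\pi_1Z$ and the maps $J_e$ and $f_e\colon S_e\to Z$. Let $A$ be a
$\pi_1Z$-module. By Lemma~\ref{lem:MV} the bound $\cd G\leq2$ follows if
\begin{equation*}
  H^2(Z;A)\longrightarrow\bigoplus_eH^2(S_e;A)
\end{equation*}
is onto.

By Lemma~\ref{lem:surface} the image of $\pi_1S_e$ is $H_e$. So Poincar\'e
duality identifies $H^2(S_e;A)$ with the coinvariants $A_{H_e}=H_0(H_e;A)$.
Under this identification $f_e^*\xi$ is the value of $\xi|_{H_e}$ on the class
of~\eqref{eq:main} in $H_2(H_e)$. By the same lemma, this is the sum of its
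values on the classes of~\eqref{eq:basic} and~\eqref{eq:cap}.

Fix an edge $e_0$ and an element $u\in A$. Let $\xi$ be the cellular cochain on
$Z$ with value $u$ on the $2$-cell of the annulus of $e_0$, and value $0$ on all
other cells. It is a cocycle, since every $3$-cell of $Z$ lies in a vertex
space. It restricts to zero on the vertex spaces, so it vanishes on all the
classes~\eqref{eq:cap}. The surface $J_e$ misses the $2$-cell of $e_0$ when
$e\neq e_0$, and passes over it exactly once when $e=e_0$.

Hence $f_e^*\xi=0$ for $e\neq e_0$. Also $f_{e_0}^*\xi$ is the image of
$\pm\gamma u$ in $A_{H_{e_0}}$, where the sign and $\gamma\in\pi_1Z$ do not
depend on $u$. Letting $e_0$ and $u$ vary proves surjectivity.

Finally, $\cd G\geq2$ because $G$ contains the non-free subgroup $\pi_1L$ of
Lemma~\ref{lem:cap}, which contains a closed surface group.
\end{proof}

Together with Theorem~\ref{thm:gd} and Proposition~\ref{prop:vc}, this proves
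the Main Theorem.

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Collapse a maximal tree in $Y$, so that its $2$-skeleton gives a finite
presentation of $G$. Since $\cd G=2$, the boundary map $C_3\to C_2$ of the
universal cover is split injective, and its cokernel is the relation module.
Each additional generator that is set equal to $1$ adds a free summand to the
relation module. So there is a finite presentation $F/R$ whose relation module
is free of finite rank $r$.

Suppose that $r$ elements normally generate $R$. The second boundary map of the
resulting presentation complex is then a surjection
$(\Z G)^r\to R/[R,R]\cong(\Z G)^r$. By Kaplansky's theorem~\cite{Kap}, a
surjective endomorphism of $(\Z G)^r$ is injective. So this $2$-complex is
aspherical, contrary to Theorem~\ref{thm:gd}.
\end{proof}


\end{document}
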